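# Energy-conserving global weak solutions for axisymmetric vortex sheets of arbitrary sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abe constructed global axisymmetric swirl-free weak solutions of the Euler equations in an infinite cylinder when $\omega_0/r\in L^q$, $3/2\le q<3$, and proved energy conservation under an additional $L^\infty$ assumption. We prove existence and energy conservation for every finite-energy axisymmetric swirl-free datum, in the cylinder and in $\mathbb R^3$. The energy equality holds at all times except possibly one. If $\omega_0/r$ is a finite measure of arbitrary sign, the vorticity remains a measure, with a bound uniform in time. For $1<q\le2$ in the cylinder, we obtain energy-conserving solutions as strong vanishing viscosity limits.

## 1. Results

Let $\Omega$ be the cylinder $\Pi=\{r<1\}$ or $\mathbb R^3$. Let $H$ be the space of axisymmetric swirl-free fields $u=u^re_r+u^ze_z$ in $L^2_\sigma(\Omega)$, and write $\operatorname{curl}u=\omega e_\theta$.

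A *weak solution* with datum $u_0\in H$ is a bounded, weakly continuous $u:[0,\infty)\to H$ such that
$$\int_0^\infty\!\!\int_\Omega (u\cdot\partial_t\varphi+u\otimes u:\nabla\varphi)\,dx\,dt=-\int_\Omega u_0\cdot\varphi(\cdot,0)\,dx$$
for all divergence-free $\varphi\in C^1_c(\overline\Omega\times[0,\infty))$ tangent to $\partial\Omega$. These are the test fields of [1]. We call $u_0\in H$ a *vortex-sheet datum* if its curl is a measure and
$$\|\omega_0/r\|_{\mathcal M}:=\int_\Omega r^{-1}\,d|\operatorname{curl}u_0|<\infty .$$
This includes $\omega_0/r\in L^1$.

### Previous results

*The cylinder.* Abe [1] constructed weak solutions with $\nabla u\in L^\infty_tL^q$ when $\omega_0/r\in L^q$, $q\in[3/2,3)$. For $q\in[3/2,2]$ he bounded the viscous dissipation by $O(\nu^{5/2-3/q})$. If also $\omega_0/r\in L^\infty$, he proved $L^2$ convergence and energy conservation.

*The whole space.* Existence is known for $\omega_0/r\in L^1\cap L^q$, $q>1$ (Jiu–Wu–Yang [13]), and for data in $L(\log L)^\alpha$, $\alpha>1/2$ (Chae–Imanuvilov [7]). Nobili–Seis [16] proved energy conservation for $q>3/2$, one sign and finite impulse. Bae–Chen–Kim [2] improved this to $q\ge4/3$ without a sign condition, and to $q>1$ under control of the absolute impulse. Brkic–Wiedemann [4] constructed non-unique admissible solutions for certain data.

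*Vortex sheets.* Delort's planar theorem [9] does not carry over to axisymmetric flows. He showed that for one-signed vorticity the usual approximations either converge strongly or have a limit that is not a solution [10]; see also [14]. Existence for axisymmetric vortex sheets, even of one sign, is described in [13] as an outstanding open problem.

Recently Li [15] solved the planar problem for arbitrary sign by convex integration. His theorem does not assert an energy inequality. Admissible solutions for general finite-energy data on the torus are constructed in [18]. To my knowledge, no previous result gives both a vorticity bound and the energy inequality for general signed sheets, even in the plane.

### New results

A *viscous approximation* of $u_0$ is a sequence $u_n$ of Navier–Stokes solutions with viscosities $\nu_n\to0$, whose data converge to $u_0$ in $H$ and have smooth vorticity compactly supported away from the axis and the wall. On $\partial\Pi$ we impose $u_n\cdot n=0$ and $\omega_n=0$, as in [1].

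**Theorem 1.** *Let $\Omega=\Pi$ or $\mathbb R^3$, and let $u_0\in H$. There are a global weak solution $u$ and a time $T_*\in[0,\infty]$ with the following properties.*

1. *At every $t\ne T_*$, the solution is strongly continuous in $L^2$ and $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$. If $T_*<\infty$, then $\|u(T_*)\|_{L^2}\le\|u_0\|_{L^2}$.*
2. *If $u_0$ is a vortex-sheet datum, then $\operatorname{curl}u(t)$ is a measure for every $t$, and*
$$\sup_{t\ge0}\int_\Omega\frac{d|\operatorname{curl}u(t)|}{r+\sqrt r}\le 2\|\omega_0/r\|_{\mathcal M}+C\|u_0\|_{L^2}$$
*with an absolute constant $C$. In particular, in the cylinder the total mass of the vorticity is bounded uniformly in time.*
3. *For $T<T_*$, every viscous approximation converges to $u$ in $C([0,T];L^2)$. For vortex-sheet data we require here that $\|\omega_n(0)/r\|_{L^1}$ be bounded. If $T_*<\infty$, there are infinitely many solutions with all these properties.*

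**Theorem 2.** *Let $\Omega=\Pi$ and $1<q\le2$. Every axisymmetric $\xi_0\in L^q(\Pi)$ equals $\omega_0/r$ for a unique $u_0\in H$. Let $u_n$ be a viscous approximation with $\omega_n(0)/r\to\xi_0$ in $L^q$. Then*
$$\nu_n\int_0^T\|\operatorname{curl}u_n\|_{L^2}^2\,dt\le C_q(\nu_nT)^{2-2/q}\|\omega_n(0)/r\|_{L^q}^2 .$$
*A subsequence converges in $C([0,T];L^2)$, for every $T$, to a weak solution with constant energy and $\nabla u\in L^\infty(0,\infty;L^q)$.*

Theorem 2 extends the existence and energy statements of [1] down to every $q>1$. It removes the $L^\infty$ assumption from the energy equality and improves the dissipation rate for $q<2$. Theorem 1 reaches $q=1$ and measures.

After $T_*$, the solutions of Theorem 1 come from convex integration. We do not claim that they are viscous limits, that they preserve the sign of $\omega$, or that $\|\omega/r\|_{\mathcal M}$ stays bounded. Whether viscous approximations of a sheet converge to a solution for all time is not settled here.

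### Method and credit

We cancel Reynolds stresses by time averages of small travelling structures, following Bruè–Colombo–Kumar [5], as does Li [15]. Our structures are versions of the intermittent jets of [6]; it is remarked in [5] that such jets can reach integrable vorticity. We also use a temporal corrector as in [8], the energy-variational inequality of [11], and a restarting argument familiar from maximal dissipation [3].

The main difficulty is that the energy and vorticity bounds compete. Cancelling a stress of energy $g$ with relative error $\varepsilon$ costs vorticity $\varepsilon^{-1}\sqrt g$. We therefore need a subsolution whose spare energy is at least a constant times $g^{3/2}$ at every time. The extremal selection in Sections 3 and 4, which produces one, is the main new step.

## 2. Stresses

Let $\rho=1$ or $\infty$ be the radius of $\Omega$. Put $\Sigma=(0,\rho)\times\mathbb R$, $y=(r,z)$ and $dm=r\,dy$. We identify a field with $(u^r,u^z)$. The inner product and norm of $L^2(m)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and $\mathbb P$ is the orthogonal projection onto $H$.

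The fields $\phi_\psi=r^{-1}(-\partial_z\psi,\partial_r\psi)$, $\psi\in C_c^\infty(\Sigma)$, are dense in $H$. To see this, symmetrize an element of $C^\infty_{c,\sigma}$ and cut off its stream function, which is $O(r^2)$, near the axis. With $\omega(u)=\partial_zu^r-\partial_ru^z$, we have
$$\langle u,\phi_\psi\rangle=\int\omega(u)\psi\,dy. \tag{2.1}$$
Define, with values in $[0,\infty]$,
$$N(u)=\int_\Sigma d|\omega(u)|,\qquad N'(u)=\int_\Sigma\sqrt r\,d|\omega(u)| .$$
By (2.1), both are convex, weakly lower semicontinuous and unchanged by $\mathbb P$. Also $2\pi N(u)=\|\omega/r\|_{\mathcal M}$. When $\omega(u)$ is a measure with $r|\omega(u)|$ finite on bounded sets, the three-dimensional curl has no additional part on the axis. This is because gradients of cutoffs at $r\sim\delta$ tend weakly to zero in $L^2_{\rm loc}$ as $\delta\to0$.

Let $\mathcal T\subset H$ consist of the axisymmetric, swirl-free, divergence-free fields in $C^1_c(\overline\Omega)$ tangent to $\partial\Omega$. For $\phi\in\mathcal T$, let $D\phi$ be the symmetric part of the $2\times2$ matrix $\nabla_y\phi$, and put
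$$\Lambda(\phi)=\max_{\overline\Sigma}\lambda_{\max}(D\phi)\ge0 .$$
Since $\phi^r(0,z)=0$, we have $-\operatorname{tr}D\phi=\phi^r/r\le\Lambda(\phi)$. Hence
$$\Lambda(-\phi)\le2\Lambda(\phi). \tag{2.2}$$

A *stress* is a symmetric $2\times2$ matrix field $R\in L^1(m)$, where matrices carry the trace norm. It defines the functional $[R](\phi)=\int R:D\phi\,dm$ on $\mathcal T$. Let $Y$ be the Banach space of these functionals, with the quotient norm.

A bounded weakly continuous $u:[0,\infty)\to H$ is a weak solution with datum $u(0)$ provided
$$\langle u(t)-u(t'),\phi\rangle=\int_{t'}^t[u\otimes u](\phi)\,d\tau\qquad(\phi\in\mathcal T,\ t'<t). \tag{2.3}$$
Indeed, a general test field can be averaged over rotations about the axis and meridian reflections, and its time dependence is handled by Riemann sums.

The *energy cost* of $F\in Y$ is
$$\Gamma(F)=\inf\Big\{\int\operatorname{tr}R\,dm:\ R\ge0,\ [R]=F\Big\}.$$
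It is sublinear, and $F\le\Gamma(F)\Lambda$ on $\mathcal T$.

**Lemma 3.** *We have $\|F\|_Y\le\Gamma(F)\le2\|F\|_Y$. There is a nonzero stress $R\ge0$ with $[R]=0$.*

*Proof.* For $0\le\mu\in L^1(m)$, put $b=r^{-1}\int_r^\rho\mu(s,z)\,ds$. Then $\int b\,dm=\int\mu\,dm$, and
$$[-\mu I](\phi)=\int\mu\phi^r\,dy=[b\,e_r\otimes e_r](\phi).$$
So $\mu I+b\,e_r\otimes e_r$ represents zero. Given $R=R_+-R_-$, add this null stress with $\mu=\operatorname{tr}R_-$. The result is nonnegative and has total trace at most $2\|R\|_{L^1}$. The lower bound on $\Gamma$ is immediate. ∎

Let $K_L=\overline\Sigma\cap\{r\le L,|z|\le L\}$, and let $|\cdot|_L$ be the $C^{1/4}$ seminorm on $K_L$.

**Lemma 4.** *(a) If $F$ is linear and $|F(\phi)|\le A|\phi|_L$ on $\mathcal T$, then $F\in Y$ and $\|F\|_Y\le C_LA$.*

*(b) If signed measures $\mu_n$ on $K_L$ have integral zero and tend weak-$*$ to zero, then $|\int f\,d\mu_n|\le o(1)|f|_L$, uniformly in $f$.*

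*Proof.* The three-dimensional strain of $\phi$ is $D\phi\oplus(-\operatorname{tr}D\phi)$. Its curl has mean zero on the solid cylinder generated by $K_L$. The inequalities of Korn and Morrey therefore give $|\phi|_L\le C_L\|D\phi\|_{L^4(K_L,m)}$. By Hahn–Banach, $F=[R]$ with $\|R\|_{L^{4/3}(K_L,m)}\le C_LA$, which gives (a). Part (b) follows from Arzelà–Ascoli. ∎

The next lemma shows that mollification in $z$ alone removes concentrated stresses at no energy cost, including those on the axis and the wall. Let $\eta_h\geq0$ be an even mollifier in $z$ supported in $(-h,h)$, and put $F_h(\phi)=F(\eta_h*\phi)$.

**Lemma 5.** *Let $F=\langle f,\cdot\rangle+[S]$, where $f\in H$ and $S$ is a stress. If $F\le A\Lambda$ on $\mathcal T$ with $A\ge0$, then $F_h\in Y$ and $\Gamma(F_h)\le A$.*

*Proof.* Apply Hahn–Banach in the space of symmetric matrix fields in $C_0(\overline\Sigma)$, with the sublinear functional $A\sup\lambda_{\max}$. This gives a matrix measure $R\ge0$ on $\overline\Sigma$, of total trace at most $A$, with $F(\phi)=\int D\phi:dR$. On the axis $(D\phi)_{rz}=0$, so we may set $R_{rz}=0$ there.

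*Step 1: $R_{rz}$ vanishes on $Z\times\mathbb R$ for every Lebesgue null set $Z$ of radii.* It suffices to treat compact $Z$ not containing $0$. Choose $L>\max Z$ and $g_n\in C_c^\infty(0,L)$ with $0\le g_n\le1$ and $g_n\to1_Z$ pointwise. Put
$$\Psi_n(r)=\int_0^r s\int_0^s g_n(s')\,ds'\,ds .$$
If $\rho=1$, subtract $\Psi_n(1)r^2$. If $\rho=\infty$, multiply by a fixed cutoff equal to $1$ on $[0,L]$.

For $\beta\in C_c^\infty(\mathbb R)$, the fields $\phi_n$ with stream functions $\Psi_n(r)\beta(z)$ lie in $\mathcal T$, have a common compact support, and tend to zero uniformly. Their gradients are bounded. Every entry of the gradient tends to zero pointwise, except that $\partial_r\phi_n^z\to1_Z\beta$.

The assumed form of $F$ gives $F(\phi_n)\to0$. Thus $\int_{Z\times\mathbb R}\beta\,dR_{rz}=0$. This holds for all $\beta$ and all compact subsets of $Z$, which proves the claim.

*Step 2.* The measure $\eta_h*R$ represents $F_h$. It is absolutely continuous with respect to the product of the $r$-marginal of $\operatorname{tr}R$ and $dz$. By Step 1 it is the sum of a nonnegative integrable stress and $\operatorname{diag}(\mu_1,\mu_2)$, where $\mu_i\ge0$ and $\partial_z\mu_i$ are finite measures. Incompressibility gives
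$$\partial_r\phi^r=\partial_zB_1\phi,\qquad \partial_z\phi^z=\partial_zB_2\phi,$$
where
$$B_1\phi=\int_0^1s\,\phi^z(sr,z)\,ds-\phi^z,\qquad B_2\phi=\phi^z .$$
Note that $|B_i\phi|_L\le2|\phi|_L$.

It remains to show, for $\mu=\mu_i$, that $\phi\mapsto\int\partial_zB_i\phi\,d\mu$ lies in $Y$ and has cost at most the mass of $\mu$. By a partition of unity and completeness of $Y$, we may assume that $\mu$ has compact support.

Let $\mu^k$ be the image of $\mu\otimes ds|_{(0,1)}$ under $(r,z,s)\mapsto((1-1/k)r+s/k,z)$. It is nonnegative and absolutely continuous, with the same mass as $\mu$. So the assertion holds for $\mu^k$. Moreover $\partial_z\mu^k\to\partial_z\mu$ weak-$*$. By Lemma 4, the difference
$$\int\partial_zB_i\phi\,d(\mu-\mu^k)=-\int B_i\phi\,d\partial_z(\mu-\mu^k)$$
lies in $Y$ and tends to zero there. Since $\Gamma$ is continuous on $Y$, the lemma follows. ∎

## 3. An extremal subsolution

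For $\phi\in\mathcal T$, put $Q_\phi(u)=[u\otimes u](\phi)-\|u\|^2\Lambda(\phi)$. This continuous quadratic form is nonpositive. It is therefore concave and weakly upper semicontinuous.

Let $\mathcal E(t)$ be nonincreasing. A weakly continuous $u:[0,\infty)\to H$ is an *$\mathcal E$-subsolution* if $\|u(t)\|^2\le\mathcal E(t)$ for all $t$ and
$$\langle u(t)-u(t'),\phi\rangle\le\int_{t'}^t\big(Q_\phi(u)+\mathcal E\Lambda(\phi)\big)\,d\tau\qquad(\phi\in\mathcal T,\ t'<t). \tag{3.1}$$
By (2.2), a subsolution satisfies
$$|\langle u(t)-u(t'),\phi\rangle|\le2\mathcal E(0)|t-t'|\Lambda(\phi). \tag{3.2}$$

We use four elementary properties.

- Subsolutions can be concatenated in time, and $\mathcal E$ can be increased.
- A countable convex combination of subsolutions with uniformly bounded profiles $\mathcal E$ is a subsolution for the combined profile. This is Jensen's inequality.
- For a constant $E$, any sequence of $E$-subsolutions has a subsequence converging weakly, locally uniformly in time, to an $E$-subsolution. This follows from (3.2), Arzelà–Ascoli and Fatou's lemma.
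- On an interval where $\|u\|^2=\mathcal E$, applying (3.1) to $\pm\phi$ gives (2.3).

We also use the following published facts: see [1, Theorem 1.1, Proposition 2.2, Lemmas 2.3 and 3.1] for $\Pi$, and [17, 12] for $\mathbb R^3$. If $a\in H$ and $\omega(a)\in C_c^\infty(\Sigma)$, the Navier–Stokes equations have a global smooth solution in $H$ with datum $a$. It satisfies
$$\|u(t)\|^2+2\nu\int_0^t\|\omega\|^2d\tau=\|a\|^2,\qquad \|\omega(t)/r\|_{L^q(m)}\le\|\omega(a)/r\|_{L^q(m)}\quad(1\le q\le\infty). \tag{3.3}$$

**Lemma 6.** *Every $a\in H$ is the initial value of a $\|a\|^2$-subsolution with $N(u(t))\le N(a)$ for all $t$.*

*Proof.* By density, $H=\{\phi_\psi:\psi\in\mathcal H\}$, where $\mathcal H\subset L^2_{\rm loc}(\Sigma)$ is the completion of $C_c^\infty(\Sigma)$ in the norm $\|\phi_\psi\|$. By the Riesz theorem, each $\omega\in C_c^\infty(\Sigma)$ is the vorticity of a unique $a_\omega\in H$. These fields are dense in $H$.

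If $N(a)<\infty$, then $a$ lies in the closure of $\{a_\omega:N(a_\omega)\le N(a)\}$. Otherwise separation would give a bounded $\psi\in\mathcal H$ with $\langle a,\phi_\psi\rangle>N(a)\|\psi\|_\infty$. Smooth truncation of an approximating sequence shows that, for any $\delta>0$, $\psi$ is a weak limit in $\mathcal H$ of test functions bounded by $\|\psi\|_\infty+\delta$. This contradicts (2.1).

So $a$ has a viscous approximation with $N(u_n(0))\le N(a)$. By (3.3), $u_n$ satisfies (2.3) up to the error
$$-\nu_n\int_{t'}^t\langle\omega(u_n),\omega(\phi)\rangle\,d\tau=O\big(\sqrt{\nu_n(t-t')}\big).$$
The compactness argument above gives a subsolution in the limit. The bound on $N$ follows from (3.3) with $q=1$ and lower semicontinuity. ∎

Fix $u_0\ne0$, the zero datum being trivial. Put $E=\|u_0\|^2$ and $M=N(u_0)$. **If $M=\infty$, all conditions and estimates involving $N$ below are to be omitted.**

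Let $\mathcal S$ be the convex set of $E$-subsolutions with
$$u(0)=u_0,\qquad \sup_tN(u(t))<2M .$$
It contains the subsolution $u^0$ given by Lemma 6. Define
$$d(t)=\sup_{u\in\mathcal S}\big(E-\|u(t)\|^2\big),\qquad T_*=\inf\{t:d(t)>0\},$$
with $\inf\emptyset=\infty$.

For $t<T_*$, all members of $\mathcal S$ have energy $E$. By convexity of $\mathcal S$ and strict convexity of the norm, they coincide on $[0,T_*)$. They satisfy (2.3) there.

**Lemma 7.** *Suppose $T_*<\infty$. There is a nondecreasing $\sigma\ge0$, positive on $(T_*,\infty)$, with*
$$\sigma(t)\ge\tfrac1{16}E^{-1/2}d(t)^{3/2},$$
*and an $(E-\sigma)$-subsolution $\bar u$ with $\bar u(0)=u_0$ and $\sup_t N(\bar u(t))\le\frac32M$.*

*Proof.* For $k\ge1$, let $t_k=\inf\{t:d(t)>4^{-k}E\}$. Suppose $t_k<\infty$. Choose $s_i\to t_k$ and $u_i\in\mathcal S$ with $\|u_i(s_i)\|^2<(1-4^{-k})E$. By (3.2) and lower semicontinuity, a subsequential limit $\tilde u$ satisfies
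$$\|\tilde u(t_k)\|^2\le(1-4^{-k})E,\qquad \sup_t N(\tilde u(t))\le2M .$$

Follow $(\tilde u+u^0)/2$ until time $t_k$, and restart from its value there using Lemma 6. This gives a subsolution $u^k$ with $N\le\frac32M$ and profile $E-\frac12 4^{-k}E\,1_{\{t\ge t_k\}}$. If $t_k=\infty$, put $u^k=u^0$. Now set
$$\bar u=\sum_{k\ge1}2^{-k}u^k,\qquad \sigma(t)=\frac E2\sum_{k:\,t_k\le t}8^{-k}.$$

Since $t_k\to T_*$, we have $\sigma>0$ after $T_*$. If $4^{-k}E<d(t)\le4^{1-k}E$, then $t_k\le t$, and so $\sigma(t)\ge\frac E28^{-k}\ge\frac E{16}(d(t)/E)^{3/2}$. ∎

## 4. Regularization

A *path* on an open interval $I$ is a pair $(v,F)\in C(I;H)\times C(I;Y)$ such that
$$\frac d{dt}\langle v,\phi\rangle=[v\otimes v](\phi)+F(\phi)\qquad(\phi\in\mathcal T).$$
We call $F$ the *residual* of $v$.

**Proposition 8.** *Suppose $T_*<\infty$. There is a path $(v,F)$ on $I=(T_*,\infty)$ with $\sup_I N(v)<2M$ and $v(t)\rightharpoonup u^0(T_*)$ as $t\downarrow T_*$, such that $g=E-\|v\|^2$ is positive and*
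$$\Gamma(F)\le(1-\gamma)g,\qquad \gamma=\tfrac1{32}\sqrt{g/E}. \tag{4.1}$$

*Proof. Step 1: mollification.* For $0<h<1$, let $\varrho_h\geq0$ be a mollifier supported in $(0,h)$. Put
$$u^h(t)=\int\bar u(t+\tau)\varrho_h(\tau)\,d\tau,\qquad v^h=\eta_h*u^h .$$
Both are smooth in time with values in $H$. Jensen's inequality and the monotonicity of $\sigma$ show that $u^h$ is an $(E-\sigma)$-subsolution. Taking right derivatives in (3.1) gives
$$G^h:=\langle\partial_tu^h,\cdot\rangle-[u^h\otimes u^h]\le(E-\sigma-\|u^h\|^2)\Lambda .$$

The residual of $v^h$ is
$$F^h=(G^h)_h+[\eta_h*(u^h\otimes u^h)-v^h\otimes v^h].$$
The last stress is nonnegative and has total trace $\|u^h\|^2-\|v^h\|^2$. By Lemma 5, $F^h(t)\in Y$ and
$$\|v^h\|^2+\Gamma(F^h)\le E-\sigma. \tag{4.2}$$

By (3.2), $\langle\partial_tu^h(t)-\partial_tu^h(t'),\cdot\rangle\le C_h|t-t'|\Lambda$. Applying Lemma 5 to this difference shows that $F^h$ is continuous in $Y$. Also $N(v^h)\le\frac32M$. As $h\to0$, we have $v^h\to\bar u$ strongly in $L^2_{\rm loc}([0,\infty);H)$, and weakly in $H$ uniformly in time.

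*Step 2: gluing.* For $j\in\mathbb Z$, put $\tau_j=T_*+2^j$ and $J_j=[\tau_j,\tau_{j+1}]$. Let $\chi_j$ increase smoothly from $0$ to $1$, with $\dot\chi_j$ supported inside $J_j$. For numbers $h_j<2^{-|j|}$ to be chosen, define on $J_j$
$$\tilde v=(1-\chi_j)v^{h_j}+\chi_jv^{h_{j+1}},\qquad b_j=v^{h_{j+1}}-v^{h_j}.$$
Then
$$\langle\partial_t\tilde v,\cdot\rangle=[\tilde v\otimes\tilde v]+\tilde F+\dot\chi_j\langle b_j,\cdot\rangle,$$
where
$$\tilde F=(1-\chi_j)F^{h_j}+\chi_jF^{h_{j+1}}+\chi_j(1-\chi_j)[b_j\otimes b_j].$$
By (4.2), $\|\tilde v\|^2+\Gamma(\tilde F)\le E-\sigma$.

Fix a scalar $\alpha\in C_c^\infty(\Sigma)$ with $\int\alpha\,dm=1$. For a cutoff $\zeta_j\in C_c^\infty(\Sigma;[0,1])$, split $b_j=b_j'+b_j''$, where
$$b_j'=\zeta_jb_j-\alpha\int\zeta_jb_j\,dm .$$
Given $\varepsilon_j>0$, we claim that $\zeta_j$ can be chosen so that, for all sufficiently small $h_j,h_{j+1}$,
$$\sup_{J_j}\|\dot\chi_j\langle b_j',\cdot\rangle\|_Y+\int_{J_j}\dot\chi_j\big(\|b_j''\|+N(b_j'')\big)\,dt<\varepsilon_j. \tag{4.3}$$

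For fixed $\zeta_j$, the first term tends to zero by Lemma 4 and uniform weak convergence. The integral of $\|b_j''\|$ tends to zero by strong convergence. So do all contributions to the integral of $N(b_j'')$, except that of $(1-\zeta_j)\omega(b_j)$.

To control this last contribution, take a compact $K\subset\Sigma$ and let $\zeta_j=1$ on $K+(\{0\}\times[-1,1])$. Uniformly in $h_j,h_{j+1}<1$, the contribution is at most
$$2\|\dot\chi_j\|_\infty\int_{\tau_j}^{\tau_{j+1}+1}|\omega(\bar u(t))|(\Sigma\setminus K)\,dt .$$
This tends to zero as $K$ exhausts $\Sigma$, which proves the claim. Each $h_j$ occurs in only two of the conditions (4.3), so all of them can be satisfied together.

Take $\varepsilon_j=c\,2^{-|j|}\sigma(\tau_j)$ with $c>0$ small, and define
$$f(t)=\sum_j\int_{T_*}^t\dot\chi_j\,\mathbb Pb_j''\,d\tau,\qquad v=\tilde v-f .$$
Then $\|f(t)\|+N(f(t))\le3c\sigma(t)$, and $f(t)\to0$ as $t\downarrow T_*$. On $J_j$ the residual of $v$ is
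$$F=\tilde F+\dot\chi_j\langle b_j',\cdot\rangle+[\tilde v\otimes\tilde v-v\otimes v],$$
and $F$ is continuous in $Y$ on $I$. For $c$ small in terms of $E$ and $M$, we obtain
$$\|v\|^2+\Gamma(F)\le E-\sigma/2,\qquad N(v)\le\tfrac74M. \tag{4.4}$$
Moreover $v(t)\rightharpoonup\bar u(T_*)=u^0(T_*)$ as $t\downarrow T_*$.

*Step 3: extremality.* Extend $v$ by $u^0$ on $[0,T_*]$. Since $F\le\Gamma(F)\Lambda$, (4.4) shows that the extension belongs to $\mathcal S$. Therefore $g\le d$. By (4.4) and Lemma 7, $g>0$ and
$$g-\Gamma(F)\ge\sigma/2\ge\tfrac1{32}E^{-1/2}g^{3/2}.$$
This is (4.1). ∎

## 5. Cancelling a stress by jets

In this section $C$ denotes absolute constants.

**Lemma 9.** *Let $F_0\in Y$ and $a>0$ with $\Gamma(F_0)\le a$. Let $0<\varepsilon<1/2$ and $\theta\in C_c^\infty(\mathbb R;[0,1])$. There are paths $(w_n,F_n)$ on $\mathbb R$, vanishing outside $\operatorname{supp}\theta$, such that, uniformly in $t$ as $n\to\infty$,*
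$$\|F_n+\theta^2F_0\|_Y+\big|\|w_n\|^2-\theta^2a\big|\le C\varepsilon a+o(1), \tag{5.1}$$
$$N'(w_n)\le C\varepsilon^{-1}\sqrt a+o(1), \tag{5.2}$$
$$\int|w_n||f|\,dm\to0\quad\text{for each }f\in L^2(m). \tag{5.3}$$

*Proof. Step 1: the stress as a time average.* By Lemma 3, $F_0$ has a nonnegative representative of total trace exactly $(1+\varepsilon)a$. Normalizing and approximating it, we find a finite sum
$$R=\sum_i g_i\,e^i\otimes e^i,\qquad 0\le g_i\in C_c(\Sigma),\quad |e^i|=1,$$
with $\int\operatorname{tr}R\,dm=a$ and $\|[R]-F_0\|_Y\le2\varepsilon a$. Fix $L$ so that $K_L$ contains a neighbourhood of $\operatorname{supp}R$.

Fix $\chi\in C_c^\infty((-1,1);[0,1])$ with $\sum_{k\in\mathbb Z}\chi^2(\tau-k)=1$, so that $\int\chi^2=1$. Let $\varphi_\kappa\ge0$ be a planar mollifier of radius $\kappa$. For $0<\kappa<l$, set
$$T_{y,e}=e\otimes e\int\chi^2(\tau)\varphi_\kappa(\cdot-y-l\tau e)\,d\tau .$$
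Let $\pi$ be the probability measure $a^{-1}\sum_i(g_im)\otimes\delta_{e^i}$. As $l\to0$, we have $a\int T_{y,e}\,d\pi\to rR$ in $L^1(dy)$, uniformly in $\kappa<l$.

Choose $l$ so small that this error is less than $\varepsilon a$. We also require that, for $y$ near $\operatorname{supp}R$, the disc $B(y,3l)$ lies in $\Sigma\cap K_L$ and $|r/r(y)-1|\le\varepsilon$ on it. Then choose $\kappa<l$ with
$$C_L\kappa^{1/4}\le\varepsilon l, \tag{5.4}$$
where $C_L$ is the constant of Lemma 4.

The map $(y,e)\mapsto T_{y,e}$ is continuous into $L^1(dy)$. So we may replace $\pi$ by an empirical measure $P^{-1}\sum_{k=1}^P\delta_{(y_k,e_k)}$, $P\ge2$, with a further error less than $\varepsilon a$. Extend $(y_k,e_k)$ periodically in $k$, and put
$$X_k(\tau)=y_k+l(\tau-k)e_k,\qquad r_k=r(y_k).$$
After a small perturbation of the $y_k$, we have $X_k(\tau)\ne X_{k+1}(\tau)$ for $k\le\tau\le k+1$. Indeed, this only requires $y_{k+1}-y_k$ to avoid a segment.

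The stress
$$\mathcal R(\tau)=\frac ar\sum_k\chi^2(\tau-k)\,\varphi_\kappa(\cdot-X_k(\tau))\,e_k\otimes e_k$$
is smooth, $P$-periodic and supported in a fixed compact subset of $\Sigma$. Its mean is $\bar{\mathcal R}=\frac a{Pr}\sum_{k=1}^PT_{y_k,e_k}$. Hence
$$\|[\bar{\mathcal R}]-F_0\|_Y\le4\varepsilon a. \tag{5.5}$$

*Step 2: the profile.* Fix $\Phi_0\in C_c^\infty(B_1)$ in the plane with $\|\partial_2^2\Phi_0\|_2=1$. Put $\Phi(x)=\varepsilon^3\Phi_0(x_1,x_2/\varepsilon^2)$ and
$$W=(\partial_2^2\Phi,-\partial_1\partial_2\Phi),\qquad U=W_1^2,\qquad S=\begin{pmatrix}0&\partial_1\partial_2\Phi\\ \partial_1\partial_2\Phi&-2\partial_1^2\Phi\end{pmatrix}.$$
Then $\operatorname{div}W=0$, $\operatorname{div}S=\partial_1W$, $\int W=0$ and $\int U=1$. Scaling gives
$$\|W_2\|_2\le C\varepsilon^2,\quad \|S\|_1\le C\varepsilon^3,\quad \|U\|_2+\|\nabla W\|_1\le C\varepsilon^{-1},\quad\|\nabla U\|_1\le C\varepsilon^{-2}. \tag{5.6}$$

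*Step 3: the perturbation.* Define the speed, sizes and amplitudes
$$V=nl,\qquad\lambda_k=\frac{\sqrt{a/r_k}}{\varepsilon^2V},\qquad\beta_k(t)=\sqrt a\,\theta(t)\chi(nt-k).$$
In orthonormal coordinates $x$ with origin $X_k(nt)$ and first axis $e_k$, put
$$W^k=\lambda_k^{-1}W(x/\lambda_k),\quad S^k=\lambda_k^{-1}S(x/\lambda_k),\quad U^k=\lambda_k^{-2}U(x/\lambda_k),\quad\varphi^k=\varphi_\kappa(\cdot-X_k(nt)).$$
Let $\mathcal Q(\tau)=\int_0^\tau(\mathcal R-\bar{\mathcal R})$, which is periodic. Set
$$A_k=\frac{\sqrt{r_k}}r\beta_kW^k,\qquad B_k=\frac{\beta_k^2}{rV}(U^k-\varphi^k)e_k,\qquad Z=-\frac{\theta^2}{nr}\operatorname{div}_y\big(r\mathcal Q(nt)\big),$$
and
$$w_n=\sum_kA_k+\mathbb P\Big(\sum_kB_k+Z\Big).$$
For large $n$, each $A_k$ has the form $\phi_\psi$ and so lies in $H$. At any time at most two indices are active, and their $A_k$ have disjoint supports. The field $Z$ and the $\varphi^k$-part of $B_k$ are $O(1/n)$ in $C^1(\Sigma)$, with fixed compact support.

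By (5.6) and the choice of $\lambda_k$,
$$\|A_k\|^2=(1+O(\varepsilon))\beta_k^2,\qquad \|B_k\|\le\frac{Ca}{\sqrt{r_k}\,V\lambda_k\,\varepsilon}+o(1)=C\varepsilon\sqrt a+o(1),$$
$$N'(A_k)\le C\varepsilon^{-1}\sqrt a+o(1),\qquad N'(B_k)\le\frac{Ca}{\sqrt{r_k}\,V\lambda_k\,\varepsilon^2}+o(1)=C\sqrt a+o(1).$$
Since $\sum\beta_k^2=a\theta^2$, these estimates prove (5.2) and the energy part of (5.1). They also give
$$\Big\|w_n\otimes w_n-\sum_kA_k\otimes A_k\Big\|_{L^1(m)}\le C\varepsilon a+o(1). \tag{5.7}$$

*Step 4: the residual.* For $\phi\in\mathcal T$,
$$\frac d{dt}\langle A_k,\phi\rangle=\sqrt{r_k}\,\dot\beta_k\int W^k\cdot\phi\,dy+\sqrt{r_k}\,\beta_kV\int S^k:D\phi\,dy .$$
Here $\dot\beta_k=O(n)$. The field $W^k$ has mean zero, and its $L^1$ norm and support diameter are $O(1/n)$. By Lemma 4(a), the first term is $O(n^{-1/4})$ in $Y$. The second has norm at most $\sqrt{r_ka}\,V\lambda_k\|S\|_1\le C\varepsilon a$.

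Next,
$$\frac d{dt}\langle B_k,\phi\rangle=\frac{2\beta_k\dot\beta_k}V\int(U^k-\varphi^k)e_k\cdot\phi\,dy+\beta_k^2\int(U^k-\varphi^k)\,e_k\otimes e_k:D\phi\,dy .$$
For large $n$, both $U^k$ and $\varphi^k$ are probability densities on the same disc of radius $\kappa$. The first term is therefore bounded by $(Ca/l+o(1))\kappa^{1/4}|\phi|_L$. By (5.4), its norm in $Y$ is at most $C\varepsilon a+o(1)$.

In the second term, the $U^k$-part differs from
$$[A_k\otimes A_k](\phi)=\beta_k^2\int\frac{r_k}r\,W^k\otimes W^k:D\phi\,dy$$
by at most $C\varepsilon a$ in $Y$. The $\varphi^k$-parts sum to $-\theta^2[\mathcal R(nt)]$.

Finally, $\langle Z,\cdot\rangle=n^{-1}\theta^2[\mathcal Q(nt)]$ has time derivative $\theta^2[\mathcal R(nt)-\bar{\mathcal R}]+O(1/n)$.

All these terms are continuous in time with values in $Y$. Adding them and using (5.5) and (5.7) proves (5.1).

*Step 5: proof of (5.3).* Take arbitrary times $t_n$. Up to $o(1)$ in $H$, we have $w_n(t_n)=\mathbb Pf_n$, where $f_n$ is bounded in $L^2(m)$ and supported in two discs of radius $O(1/n)$. Hence $\mathbb Pf_n\rightharpoonup0$.

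Along a subsequence the centres converge. Away from the axis and the two limiting circles in $\Omega$, the field $\mathbb Pf_n$ is divergence-free and curl-free, hence harmonic. It therefore tends to zero locally uniformly there. Boundedness in $L^2$ now gives $|\mathbb Pf_n|\rightharpoonup0$, which proves (5.3). ∎

Fix an orthonormal basis $(f_i)$ of $H$. The norm $|w|_*=\sum_i2^{-i}|\langle w,f_i\rangle|$ metrizes weak convergence on bounded sets.

**Proposition 10.** *Let $(v,F)$ be a path on $I$. Let $a,\varepsilon,\vartheta$ be positive continuous functions on $I$ with $\varepsilon<1$ and $\Gamma(F)\le a$. There is a path $(v+w,F')$ such that, at every time,*
$$\|F'\|_Y\le\varepsilon a,\qquad\big|\|v+w\|^2-\|v\|^2-a\big|\le\varepsilon a,$$
$$\|w\|\le C\sqrt a,\qquad N'(w)\le C\varepsilon^{-1}\sqrt a,\qquad|w|_*\le\vartheta .$$

*Proof.* Let $c$ be a small absolute constant. Choose a locally finite family $\theta_j\in C_c^\infty(I;[0,1])$, $j\in\mathbb N$, with $\sum\theta_j^2=1$ and each time in at most two supports. Let $F^j,a_j,\varepsilon_j$ be the values of $F,a,\varepsilon$ at a point of $\operatorname{supp}\theta_j$. Take the supports so short that on each of them
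$$\|F-F^j\|_Y+|a-a_j|\le c\varepsilon a,\qquad \varepsilon/2\le\varepsilon_j\le2\varepsilon .$$

Apply Lemma 9 successively to $(F^j,a_j,c\varepsilon_j,\theta_j)$, obtaining paths $(w^j,G^j)$. At step $j$, take $n$ so large that the $o(1)$ terms are absorbed, $|w^j|_*\le\vartheta/2$, and
$$\int|w^j|\Big(|v|+\sum_{i<j}|w^i|\Big)dm\le c\varepsilon a .$$
This is possible because (5.3) is uniform for $f$ in compact subsets of $L^2(m)$.

Put $w=\sum_j w^j$. The residual of $v+w$ is
$$\sum_j\theta_j^2(F-F^j)+\sum_j(G^j+\theta_j^2F^j)-\Big[(v+w)^{\otimes2}-v^{\otimes2}-\sum_j(w^j)^{\otimes2}\Big].$$
Its norm is at most $Cc\varepsilon a$, and the same bound holds for the energy error. Choose $c$ with $Cc\le1$. The remaining estimates follow from Lemma 9, because at most two $w^j$ are nonzero at any time. ∎

## 6. Proof of Theorem 1

If $T_*=\infty$, take $u=u^0$. Otherwise put $u=u^0$ on $[0,T_*]$, and let $(v_0,F_0)=(v,F)$ be the path of Proposition 8.

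We construct paths $(v_k,F_k)$ on $I=(T_*,\infty)$, with $v_{k+1}=v_k+w_k$, by Proposition 10. Write $g_k=E-\|v_k\|^2$. Fix $\delta>0$, and at step $k$ take $\vartheta=\delta2^{-k-1}(t-T_*)$.

At step $0$, use $a=(1-\gamma)g$ and $\varepsilon=\gamma/8$, as (4.1) permits. Then
$$\tfrac78\gamma g\le g_1\le\tfrac98\gamma g,\qquad\Gamma(F_1)\le\tfrac14\gamma g\le\tfrac12g_1 .$$
The choice of $\gamma$ makes the vorticity cost independent of time:
$$N'(w_0)\le C\gamma^{-1}\sqrt g=32C\sqrt E .$$

At step $k\ge1$ we have $\Gamma(F_k)\le g_k/2$, and we use $a=g_k/2$ and $\varepsilon=1/8$. Then
$$\tfrac7{16}g_k\le g_{k+1}\le\tfrac9{16}g_k,\qquad\Gamma(F_{k+1})\le\tfrac18g_k\le\tfrac12g_{k+1},$$
so the induction continues. Consequently, uniformly on $I$,
$$0<g_k\le(9/16)^kE,\qquad \|w_k\|+N'(w_k)\le C(3/4)^k\sqrt E .$$

Thus $v_k$ converges uniformly to some $u\in C(I;H)$ with $\|u\|^2=E$. Since $F_k\to0$ uniformly in $Y$, the limit satisfies (2.3) on $I$. Since $|u-v|_*\le\delta(t-T_*)$, it joins $u^0$ weakly continuously at $T_*$. So (2.3) holds on $[0,\infty)$. Before $T_*$, weak continuity and constancy of the norm give strong continuity. This proves assertion 1.

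For assertion 2, we have $N(u)\le M$ up to time $T_*$. Afterwards, $N(v)\le2M$ and $N'(u-v)\le C\sqrt E$. The claimed bound follows from $r/(r+\sqrt r)\le\min(1,\sqrt r)$.

For assertion 3, let $u'$ be a subsequential weak limit of a viscous approximation as in the statement. By the proof of Lemma 6, it is an $E$-subsolution, and $\sup_t N(u'(t))<\infty$ when $M<\infty$. For small $\lambda>0$, we have $(1-\lambda)u^0+\lambda u'\in\mathcal S$. Hence $u'=u^0$ on $[0,T_*)$.

The whole sequence therefore converges weakly to $u$, uniformly on $[0,T]$ for $T<T_*$. The set $u([0,T])$ is compact in $H$, and $\|u_n(t)\|^2\le\|u_n(0)\|^2\to E=\|u(t)\|^2$. Expanding $\|u_n-u\|^2$ gives uniform strong convergence.

Finally, suppose $T_*<t_1<\infty$. As $\delta\to0$, the constructed values $u(t_1)$ converge weakly to $v(t_1)$. They all have energy $E$, whereas $\|v(t_1)\|^2<E$. So infinitely many of them are distinct. ∎

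## 7. Proof of Theorem 2

Here $\rho=1$, and $\|\cdot\|_q$ is the norm of $L^q(m)$.

*The Biot–Savart map.* We have $\|\nabla\psi\|_{L^2(dy)}\le\|\phi_\psi\|$. By the Poincaré and Sobolev inequalities in the strip, $\phi_\psi\mapsto\psi$ is bounded from $H$ to $L^{q'}(m)$. By Rellich's theorem it is compact after restriction to $|z|\le L$.

By (2.1), its adjoint sends $\xi\in L^q(m)$ to the unique $u\in H$ with $\omega(u)=r\xi$. This defines $u_0$ and shows that the approximations in the theorem exist. It also shows that bounded subsets of $L^q(m)$ with uniformly small tails in $z$ give precompact sets of velocities.

*The $L^q$ estimate.* We drop the index $n$. The function $\xi=\omega/r$ vanishes on the wall and solves $\mathcal L\xi=0$, where
$$\mathcal L=\partial_t+u\cdot\nabla-\nu\Big(\Delta+\frac2r\partial_r\Big).$$
Let $f=\pm\xi-\Theta(z)$ with $0\le\Theta\in C_c^\infty(\mathbb R)$. Then $f_+$ vanishes on the wall. Multiplying $\mathcal Lf$ by $qf_+^{q-1}$, regularized as in [1, Proposition 2.4], gives
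$$\frac d{dt}\|f_+\|_q^q+\nu q(q-1)\int_{\{f>0\}}f^{q-2}|\nabla f|^2dm\le q\|u^z\Theta'-\nu\Theta''\|_q\|f_+\|_q^{q-1}. \tag{7.1}$$
The term $2r^{-1}\partial_r$ contributes $-2\nu\int f_+^q(0,z)\,dz\le0$ to the right side and has been dropped.

*Compactness.* Take $\Theta=\lambda\zeta(z/L)$, where $\zeta\ge0$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. By (7.1) and Hölder's inequality, for $t\le T$,
$$\|\xi(t)1_{|z|>2L}\|_q\le2\|(|\xi(0)|-\Theta)_+\|_q+C\lambda T\big(L^{1/q-3/2}\|u(0)\|+\nu L^{1/q-2}\big).$$
The initial values converge in $L^q$. So the right side is small uniformly in $n$ if first $\lambda$ and then $L$ are large.

Hence $\{u_n(t):n\ge1,\ t\le T\}$ is precompact in $H$. Together with the weak equicontinuity from the proof of Lemma 6, this gives a subsequence converging in $C([0,T];H)$ for every $T$. The limit satisfies (2.3). The estimate $\|\nabla u\|_{L^q}\le C\|\operatorname{curl}u\|_{L^q}$ of [1, Lemma 3.5] and (3.3) give $\nabla u\in L^\infty_tL^q$.

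*Dissipation.* Hölder's inequality gives
$$\|\nabla\xi\|_q^2\le\|\xi\|_q^{2-q}\int_{\{\xi\neq0\}}|\xi|^{q-2}|\nabla\xi|^2dm .$$
So (7.1) with $\Theta=0$ yields
$$\nu\int_0^T\|\nabla\xi\|_q^2\,dt\le C_q\|\xi(0)\|_q^2. \tag{7.2}$$

The function $h=r^{3/2}\xi$ vanishes on $\partial\Sigma$, with $\|h\|_{L^2(dy)}=\|\omega\|$ and $\|h\|_{L^q(dy)}\le\|\xi\|_q$. Since $\xi=0$ at $r=1$, Hardy's inequality gives
$$\int r^{q/2}|\xi|^q\,dy\le C\int r^{3q/2}|\partial_r\xi|^q\,dy .$$
Hence $\|\nabla h\|_{L^q(dy)}\le C\|\nabla\xi\|_q$. The planar Gagliardo–Nirenberg inequality, with $s=2/q-1\in[0,1)$, now gives
$$\|\omega\|\le C_q\|\xi\|_q^{1-s}\|\nabla\xi\|_q^{s}.$$
By (3.3), (7.2) and Hölder's inequality in time,
$$\nu\int_0^T\|\omega\|^2dt\le C_q(\nu T)^{1-s}\|\xi(0)\|_q^2 .$$
This is the stated rate. It tends to zero, so the energy identity in (3.3) passes to the strong limit and gives conservation of energy. ∎
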